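\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\OO}{\mathscr O}
\newcommand{\NN}{\mathscr N}
\newcommand{\MM}{\mathscr M}
\newcommand{\FF}{\mathscr F}
\newcommand{\TT}{\mathcal T}
\newcommand{\qq}{\mathfrak q}
\newcommand{\mm}{\mathfrak m}
\newcommand{\uu}{\mathsf u}
\newcommand{\rr}{\mathsf r}
\newcommand{\xx}{\mathbf x}
\newcommand{\Km}{K_{\min}}
\renewcommand{\Re}{\operatorname{Re}}
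\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Tunneling along the apparent contour]{Magnetic tunneling along the apparent contour\\ of a three-dimensional body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The semiclassical Neumann Laplacian with constant magnetic field is studied in a smooth bounded domain of $\R^3$. Its low-lying states concentrate near the curve where the field is tangent to the boundary. When the Helffer--Morame energy has two symmetric non-degenerate minima on this curve, an asymptotic formula is proved for the gap between the first two eigenvalues. Neither analyticity nor a small variation of the geometry is assumed. The proof combines a count of the complex roots of the Montgomery pencil with optimal Agmon estimates, obtained from a Grushin problem for the conjugated operator.
\end{abstract}

\maketitle

\section{Introduction}

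\subsection{From plane domains to solid bodies}

\subsubsection{The operator}
Let $\Omega\subset\R^3$ be a smooth, bounded, connected open set, with inward unit normal $\mathbf n$. Let $\mathbf A=\frac12(-x_2,x_1,0)$, so that $\mathbf B=\nabla\times\mathbf A=(0,0,1)$. We study the Neumann magnetic Laplacian $\mathscr L_h$, whose quadratic form is
\[
\mathscr Q_h(\psi)=\int_\Omega|(-ih\nabla-\mathbf A)\psi|^2\,\dd\xx,\qquad\psi\in H^1(\Omega).
\]
Its eigenvalues are denoted by $\lambda_1(h)\le\lambda_2(h)\le\dots$

\subsubsection{Surface superconductivity and the apparent contour}
The behavior of $\lambda_1(h)$ as $h\to0$ governs the onset of superconductivity in a strong field \cite{FH}. Two model operators describe it.

The first is the de Gennes operator $D_\tau^2+(\xi-\tau)^2$ on $\R_+$, with Neumann condition. Its lowest eigenvalue $\Theta(\xi)$ tends to $+\infty$ at $-\infty$ and to $1$ at $+\infty$. It has a unique minimum $\Theta_0=\Theta(\xi_0)<1$, and $\delta_0=\Theta''(\xi_0)/2$ belongs to $(0,1)$ \cite[Section 3.2]{FH}. The second is the Montgomery operator
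\[
\mathfrak M(z)=D_y^2+(y^2-z)^2\quad\text{on }L^2(\R).
\]
For real $z$, its lowest eigenvalue is denoted by $\nu(z)$, and $\nu_0=\min\nu$.

Lu and Pan \cite{LP} showed that $\lambda_1(h)\sim\Theta_0h$. The relevant set is the \emph{apparent contour}
\[
\Gamma=\{\xx\in\partial\Omega:b(\xx)=0\},\qquad b=\mathbf B\cdot\mathbf n.
\]
Suppose that the tangential gradient $\nabla b$ does not vanish on $\Gamma$ and that $\Gamma$ is connected. We parametrize $\Gamma$ by arc-length, $\gamma:\R/L\mathbb Z\to\Gamma$, so that $(\gamma',-\nabla b,\mathbf n)$ is direct. Along $\Gamma$, we set
\[
\beta=|\nabla b|,\quad \mathfrak a=1-(1-\delta_0)(\mathbf B\cdot\gamma')^2,\quad
K=\nu_0\Big(\frac{\delta_0\mathfrak a\beta^2}{4}\Big)^{\frac13},\quad
\ell=\Big(\frac{\mathfrak a^2\beta}{2\delta_0}\Big)^{\frac13}.
\]
Helffer and Morame \cite{HM} proved, under generic assumptions, that
\[
\lambda_1(h)=\Theta_0h+\Km h^{\frac43}+o(h^{\frac43}).
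\]
When $K$ has a single non-degenerate minimum, H\'erau and Raymond \cite{HR} expanded the low-lying eigenvalues far enough to see gaps of order $h^{5/3}$. When a symmetry produces two minima, expansions in powers of $h$ no longer separate $\lambda_1$ from $\lambda_2$.

\subsubsection{Tunneling formulas in the plane}
The two-dimensional version of this problem was solved by Bonnaillie-No\"el, H\'erau and Raymond \cite{BHR}. The usual Agmon identity does not give the true tangential decay there. Their idea is to conjugate the operator by the weight solving the \emph{effective} eikonal equation, and to invert the resulting non-self-adjoint operator through a Grushin problem.

This idea was then applied to magnetic steps \cite{FHK} and smoothed triangles \cite{HKS}; see also \cite{FGMR} for magnetic wells. The work closest to ours is that of Abou Alfa \cite{AA}, on planar fields vanishing along a curve. The Montgomery operator appears there with a complex parameter, and the field is assumed to vary little along the curve.

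All these results are two-dimensional. To our knowledge, the following question has remained open, even for an ellipsoid and even at the level of the exponential rate.
\begin{center}
\emph{What is the size of $\lambda_2(h)-\lambda_1(h)$ for a symmetric body in $\R^3$?}
\end{center}

\subsubsection{A complex eikonal equation}
Between the minima of $K$, the momentum along $\Gamma$ is complex, and its imaginary part is not small. Perturbation theory around the minimum of $\nu$ is therefore insufficient. Call $z\in\C$ a \emph{root at energy $E$} if $\mathfrak M(z)-E$ is not injective. The kernel is then a line, and the multiplicity of the root is the maximal length of a Jordan chain of the pencil $z\mapsto\mathfrak M(z)-E$. For $E=0$, this pencil goes back to Pham The Lai and Robert \cite{PR}.

\begin{theorem}\label{thm.roots}
For every $E\in[0,\nu_0]$, the strip $(\Im z)^2\le\frac32-E$ contains exactly two roots, counted with multiplicity. If $E<\nu_0$, they are simple and of the form $z(E)$, $\overline{z(E)}$, with $\Im z(E)>0$. If $E=\nu_0$, they merge into a double real root $z(\nu_0)=z_0$, and $\nu''(z_0)>0$.
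\end{theorem}

The uniqueness and non-degeneracy of the real minimum $z_0$ are known \cite{He}. What we need is the global statement. It allows us to define, on the whole contour,
\begin{equation}\label{eq.sigma}
\sigma(s)=\ell(s)\,z\Big(\nu_0\frac{\Km}{K(s)}\Big).
\end{equation}

\subsection{Statement of the main result}

\begin{assumption}\label{hyp}
The contour $\Gamma$ is connected and $\nabla b\neq0$ on $\Gamma$. Moreover:
\begin{enumerate}[\rm i)]
\item $K$ reaches its minimum at exactly two points $s_1<s_2<s_1+L$, and $K''>0$ at these points.
\item Some Euclidean isometry preserves $\Omega$, maps $\mathbf B$ to $\pm\mathbf B$, and exchanges $\gamma(s_1)$ and $\gamma(s_2)$.
\end{enumerate}
\end{assumption}

The two arcs joining the wells have the actions
\[
S_+=\int_{s_1}^{s_2}\Im\sigma\,\dd s,\qquad S_-=\int_{s_2}^{s_1+L}\Im\sigma\,\dd s,\qquad S=\min(S_+,S_-).
\]

\begin{theorem}\label{thm.main}
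Under Assumption \ref{hyp}, there exist constants $C_\pm>0$ and $S'_\pm,F_0,F_1\in\R$ such that, as $h\to0$,
\begin{multline*}
\lambda_2(h)-\lambda_1(h)=h^{\frac32}\Big|C_+e^{-\mathcal S_+(h)}e^{iF(h)}+C_-e^{-\mathcal S_-(h)}\Big|\\
+\OO\Big(h^{\frac53}\big(e^{-\mathcal S_+(h)}+e^{-\mathcal S_-(h)}\big)\Big),
\end{multline*}
where $\mathcal S_\pm(h)=S_\pm h^{-1/3}+S'_\pm h^{-1/6}$ and
\[
F(h)=\int_0^L\Big(\frac{\mathbf A\cdot\gamma'}{h}+\xi_0\frac{(\mathbf B\times\mathbf n)\cdot\gamma'}{h^{1/2}}+\frac{\Re\sigma}{h^{1/3}}\Big)\dd s+\frac{F_1}{h^{1/6}}+F_0.
\]
\end{theorem}

\begin{corollary}\label{cor.cross}
Suppose that the isometry in Assumption \ref{hyp} is $\xx\mapsto-\xx$ or the half-turn about the $x_3$-axis. Then $C_+=C_-$, $\mathcal S_+=\mathcal S_-$, and
\[
\lambda_2(h)-\lambda_1(h)=2C_+h^{\frac32}e^{-\mathcal S_+(h)}\Big(\big|\cos\tfrac{F(h)}2\big|+\OO(h^{\frac16})\Big).
\]
Moreover, $\lambda_1(h)=\lambda_2(h)$ along a sequence $h\to0$.
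\end{corollary}

\begin{remark}
Here are some comments on these statements.
\begin{enumerate}[\rm i)]
\item Corollary \ref{cor.cross} applies to every ellipsoid $\sum x_j^2/a_j^2<1$ with $a_1\ne a_2$. The contour is the equator, $\mathfrak a=1$, and $\beta=a_3^{-2}(x_1^2/a_1^4+x_2^2/a_2^4)^{-1/2}$. The wells are the ends of the shorter horizontal axis.
\item The first sentence of Assumption \ref{hyp} holds for every convex body with positive Gauss curvature. In that case, $F(h)$ starts with $-|D|h^{-1}+\xi_0|\partial D|h^{-1/2}$, where $D$ is the projection of $\Omega$ along $\mathbf B$.
\item If $S_+\ne S_-$, one arc dominates and $\lambda_1(h)$ is simple for small $h$.
\item The constants $C_\pm$, $S'_\pm$, $F_0$, $F_1$ come from the first steps of a WKB recursion, see \eqref{eq.final}. We do not give them in closed form.
\item The usual Agmon identity allows the decay rate $(K-\Km)^{1/2}$. By \eqref{eq.moments}, the true rate $\Im\sigma$ is at least $(\mathfrak a/\delta_0)^{1/2}$ times as large.
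\end{enumerate}
\end{remark}

\subsection{Organization and strategy}
Section \ref{sec.roots} proves Theorem \ref{thm.roots}. Section \ref{sec.geom} describes the operator near $\Gamma$. In Section \ref{sec.wkb}, two formal Grushin problems produce a WKB state, in the spirit of \cite{BHR16} and of the two reductions in \cite{HR}. Section \ref{sec.limit} classifies the limits of solutions at the scale $h^{1/3}$.

Section \ref{sec.agmon} contains the main estimate, Theorem \ref{thm.agmon}. Its form and its use are taken from \cite{BHR}: the operator conjugated by the optimal weight is invertible, up to one term located at the well. The proof is different. We border the operator with the WKB state itself, and we replace the pseudo-differential parametrix by a compactness argument of the kind used in homogenization \cite{AL}. Section \ref{sec.int} computes the Helffer--Sj\"ostrand interaction matrix \cite{HS}.

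\section{Complex roots of the Montgomery pencil}\label{sec.roots}

In this section, $E\in[0,\nu_0]$, $z=p+iq$, and $\mathsf L=\mathfrak M(z)-E$. We have
\[
\mathsf L=\mathfrak M(p)-E-q^2-2iq(y^2-p).
\]
We write $\langle\cdot\rangle$ for a convex combination of expectation values in normalized functions. If $\langle\mathsf L\rangle=0$ and $q\ne0$, then
\begin{equation}\label{eq.moments}
\langle y^2\rangle=p,\qquad\langle\mathfrak M(p)\rangle=E+q^2.
\end{equation}

\subsection{A priori localization}

\begin{lemma}\label{lem.p}
If $\langle y^2\rangle=p$ and $\langle\mathfrak M(p)\rangle\le\frac32$, then $0<p<\frac32$.
\end{lemma}

\begin{proof}
Let $W(y)=\frac32y^2-2y$ on $[0,2]$ and $W(y)=y^2-2$ for $y\ge2$. This function is continuous and $W(0)=0$. Expanding $\|f'+Wf\|^2$ gives $\int_0^\infty|f'|^2\ge\int_0^\infty(W'-W^2)|f|^2$, with no condition on $f(0)$. The function $(y^2-2)^2+W'-W^2$ equals $2y$ for $y>2$, and it equals
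\[
\tfrac74+\tfrac14(y-1)^2(1+14y-5y^2)
\]
on $[0,2]$. So the form of $\mathfrak M(2)$ on each half-line is larger than $\frac74$.

For $p\ge2$, put $a=\sqrt p-\sqrt2$. We have $|y^2-p|\ge2$ on $[0,a]$, and $|y^2-p|\ge|(y-a)^2-2|$ for $y\ge a$. Hence $\langle\mathfrak M(p)\rangle>\frac74$. For $\frac32\le p\le2$, the constraint gives $\langle\mathfrak M(p)\rangle=\langle\mathfrak M(2)\rangle-(2-p)^2>\frac32$.
\end{proof}

Odd normalized functions satisfy $\|f'\|\,\|yf\|\ge\frac32$. If $\|yf\|^2=p<\frac32$, this forces $\|f'\|^2>\frac32$. So there is no non-real root in the strip with an odd eigenfunction. There is no real one either, since ground states are even. We now work in the even subspace.

\subsection{Proof of Theorem \ref{thm.roots}}
Let $H_0,H_2,H_4,\dots$ be the normalized even eigenfunctions of $D_y^2+2y^2$, with eigenvalues $\sqrt2,5\sqrt2,9\sqrt2,\dots$ A computation gives
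\begin{equation}\label{eq.hermite}
\mathsf LH_0=\Delta(z)H_0+(p_1-z)H_2+\sqrt{3/8}\,H_4,\qquad \Delta(z)=(z-p_0)^2+c_0-E,
\end{equation}
where $p_0=\frac{\sqrt2}4$, $p_1=\frac{3\sqrt2}4-1$ and $c_0=\frac{\sqrt2}2+\frac14$. In particular, $\nu_0\le c_0<\frac32$.

Let $P$ be the projection on $H_0$ and $U=2P-1$. For $\theta\in[0,1]$, set
\[
\mathsf L_\theta=\tfrac{1+\theta}2\,\mathsf L+\tfrac{1-\theta}2\,U\mathsf LU.
\]
This amounts to multiplying the off-diagonal blocks of $\mathsf L$ by $\theta$. A non-real root of $\mathsf L_\theta$ satisfies \eqref{eq.moments}. A real root minimizes $\nu$, and then \eqref{eq.moments} holds for the ground state by the Feynman--Hellmann formula. By Lemma \ref{lem.p}, all the roots of $\mathsf L_\theta$ in the closed strip satisfy $0<p<\frac32$.

Since $(y^2-p)^2\ge2(y^2-p)-1$, we have in this part of the strip
\[
\Re\mathsf L\ge\mathsf D:=D_y^2+2y^2-2p-\tfrac52,
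\]
and $\mathsf D>0$ on the range of $P^\perp$. So $P^\perp\mathsf LP^\perp$ is invertible, and
\[
|\langle(P^\perp\mathsf LP^\perp)^{-1}f,g\rangle|\le\|\mathsf D^{-\frac12}f\|\,\|\mathsf D^{-\frac12}g\|.
\]
By \eqref{eq.hermite} and the Schur complement formula, a root of $\mathsf L_\theta$ satisfies
\begin{equation}\label{eq.schur}
|\Delta(z)|\le B(p,q^2):=\frac{(p-p_1)^2+q^2}{4.571-2p}+0.052.
\end{equation}
Here we used $5\sqrt2-\frac52>4.571$ and $\frac38(9\sqrt2-\frac{11}2)^{-1}<0.052$.

Let us check that \eqref{eq.schur} fails on the boundary $q^2=\frac32-E$. Put $d=\frac32-c_0=0.5428\ldots$ and $Y=p-p_0$. Then $q^2\in[d,\frac32]$ and
\[
|\Delta|^2=Y^4+(4q^2-2d)Y^2+d^2.
\]
For $0<p\le p_0$, we have $B\le B(p_0,\frac32)<0.47<d\le|\Delta|$.

Let $p_0\le p\le\frac32$. Since $|\Delta|$ is concave in $q^2$ and $B$ is affine in $q^2$, it is enough to consider $q^2=d$ and $q^2=\frac32$. In the first case, $|\Delta|=Y^2+d$. In the second, $|\Delta|^2\ge d^2+(2.2\,Y)^2$. This gives the affine minorants of $|\Delta|$ listed below. As $B$ is convex in $p$, it suffices to compare them with $B$ at the ends of each interval.
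\[
\begin{array}{c|c|c|c|c}
q^2&p&\text{minorant}&\text{its end values exceed}&\text{those of $B$ are below}\\\hline
d&[p_0,1]&Y+0.29&0.28,\ \ 0.93&0.22,\ \ 0.61\\
d&[1,3/2]&2Y-0.46&0.83,\ \ 1.83&0.61,\ \ 1.72\\
3/2&[p_0,1]&0.88\,Y+0.48&0.47,\ \ 1.04&0.47,\ \ 0.98\\
3/2&[1,3/2]&2.2\,Y&1.42,\ \ 2.52&0.98,\ \ 2.33
\end{array}
\]

Thus the roots of $\mathsf L_\theta$ in the strip stay bounded and never meet its boundary. By the operator version of Rouch\'e's theorem \cite{GS}, their total multiplicity does not depend on $\theta$. For $\theta=0$, they are the two zeros of $\Delta$.

If $E<\nu_0$, no root is real, and the set of roots is invariant under conjugation. If $E=\nu_0$, each minimizer of $\nu$ is a root whose multiplicity is the order of vanishing of $\nu-\nu_0$. The theorem follows.\qed

\section{The operator near the apparent contour}\label{sec.geom}

From now on,
\[
\eps=h^{\frac16},\qquad\hbar=\eps^2,\qquad\NN=h^{-\frac43}(\mathscr L_h-\Theta_0h),
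\]
and $\qq$ is the form of $\NN$. Scalar products are linear in the first variable. For $v\in\operatorname{Dom}\NN$ and a real Lipschitz function $\chi$,
\begin{equation}\label{eq.ims}
\qq(\chi v)=\Re\langle\NN v,\chi^2v\rangle+\hbar^2\|v\nabla\chi\|^2.
\end{equation}

\subsection{Coordinates and rescaling}
Let $t$ be the distance to $\partial\Omega$. Let $(s,r)$ be Fermi coordinates of $\partial\Omega$ along $\Gamma$, chosen so that $b=-\beta r+\OO(r^2)$. For a small $r_0>0$, we consider the tubes $\TT=\{|r|,t\le r_0\}$ and $\TT'=\{|r|,t\le2r_0\}$.

We view $\mathbf e=\mathbf B\times\mathbf n$ as a one-form on $\partial\Omega$. It satisfies $|\mathbf e|^2=1-b^2$. On $\Gamma$, we have $\mathbf e=\cos\vartheta\,\dd s+\sin\vartheta\,\dd r$, with $\sin^2\vartheta=(\mathbf B\cdot\gamma')^2$.

Integrating the field along the normals gives a gauge in which the potential is the tangential form $\mathcal A_0+t\mathbf e+\OO(t^2)$. Here $\dd\mathcal A_0$ is $b$ times the area form. Integrating in $r$, we may also assume that
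\[
\mathcal A_0=\big(\mathbf A(\gamma)\cdot\gamma'+\tfrac12\beta r^2+\OO(r^3)\big)\dd s.
\]
Over an arc of $\Gamma$ containing a base point $s_0$, we set
\[
\Xi=\frac1h\int_{s_0}^s\mathbf A\cdot\gamma'+\frac{\xi_0}{h^{1/2}}\Big(\int_{s_0}^s\cos\vartheta+r\sin\vartheta\Big),\qquad
\tilde v(s,\rho,\tau)=\eps^{\frac72}(e^{-i\Xi}v)(s,\hbar\rho,\eps^3\tau).
\]
The measure for $\tilde v$ is $(1+\OO(|r|+t))\hbar^{-1}\dd s\,\dd\rho\,\dd\tau$. The boundary condition is $\partial_\tau\tilde v=0$.

The tangential part of $h^{-1/2}(-ih\nabla-\mathbf A)$ is
\[
(\xi_0-\tau)\mathbf e+\eps\mathbf p+\OO(\eps^3\tau^2),\qquad\mathbf p=-i\hbar\,\dd-\eps^{-4}\mathcal A_0-\eps^{-1}\xi_0\mathbf e.
\]
On $\tilde v$, the components of $\mathbf p$ act as $\hbar D_s-\beta\rho^2/2$ and $D_\rho$, up to multiplications by $\OO(\eps|\rho|+\eps^2|\rho|^3)$. Let
\[
X=\cos\vartheta\,(\hbar D_s-\tfrac{\beta\rho^2}2)+\sin\vartheta\,D_\rho,\qquad
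Y=-\sin\vartheta\,(\hbar D_s-\tfrac{\beta\rho^2}2)+\cos\vartheta\,D_\rho.
\]
Since $|\mathbf e|^2=1+\OO(\eps^4\rho^2)$, Taylor's formula gives $\eps^2\NN\sim\sum_k\eps^kN_k$, with
\begin{equation}\label{eq.exp}
\begin{gathered}
N_0=D_\tau^2+(\xi_0-\tau)^2-\Theta_0,\qquad N_1=2(\xi_0-\tau)X,\\
N_2=X^2+Y^2+k_0(s)\rho\,(\xi_0-\tau),
\end{gathered}
\end{equation}
for some smooth function $k_0$. Each $N_k$ is a polynomial in $\hbar D_s,D_\rho,D_\tau,\rho,\tau$ with smooth coefficients in $s$. The coefficients of the remainders grow polynomially in $(\rho,\tau)$.

Let $\uu$ be the positive normalized ground state of $N_0$, and $\mathsf R$ the reduced resolvent. By \cite[Section 3.2]{FH}, $\mathsf R$ preserves the Schwartz class, and
\[
\langle(\xi_0-\tau)\uu,\uu\rangle=0,\qquad1-4\langle\mathsf R(\xi_0-\tau)\uu,(\xi_0-\tau)\uu\rangle=\delta_0.
\]
For $f=f(s,\rho)$, set $Jf=\big(1-\eps\mathsf RN_1+\eps^2(\mathsf RN_1\mathsf RN_1-\mathsf RN_2)\big)(f\uu)$. These identities give
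\begin{equation}\label{eq.lift}
\NN Jf=(\MM f)\uu+\OO(\eps),\qquad\MM=\delta_0X^2+Y^2.
\end{equation}
This holds whenever $f$ and its derivatives with respect to $\hbar\partial_s$ and $\partial_\rho$ decay rapidly in $\rho$, uniformly in $\eps$. The remainder then decays rapidly in $(\rho,\tau)$. To view such functions on $\Omega$, we always multiply them by a fixed product cutoff $\chi_0(r,t)$, equal to $1$ near $\Gamma$ and supported in $\{|r|,t<r_0\}$.

\subsection{The model operator}
Let $\MM_s$ be the operator on $\R^2_{x,\rho}$ obtained from $\MM$ by freezing the coefficients at $s$ and replacing $\hbar D_s$ by $D_x$. Replacing $D_x$ by $\varsigma\in\C$ defines an operator $M(s,\varsigma)$ on $L^2(\R_\rho)$.

This operator is globally elliptic, of the same type as $D_\rho^2+\rho^4$. It is thus Fredholm of index $0$ on a fixed domain. Tempered solutions with Schwartz data are Schwartz, and inverses act on $\mathscr S(\R)$ smoothly in the parameters. With $\iota=(\delta_0-1)\mathfrak a^{-1}\sin\vartheta\cos\vartheta$, we have
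\[
M(s,\varsigma)=\mathfrak a\Big(D_\rho+\iota\big(\varsigma-\tfrac{\beta\rho^2}2\big)\Big)^2+\frac{\delta_0}{\mathfrak a}\big(\varsigma-\tfrac{\beta\rho^2}2\big)^2.
\]
Conjugation by $\exp(i\iota(\varsigma\rho-\beta\rho^3/6))$ and a dilation turn it into $\nu_0^{-1}K(s)\,\mathfrak M(\varsigma/\ell(s))$. Jordan chains decay faster than any exponential, so this preserves roots and multiplicities. In particular, $M(s,\varsigma)\ge K(s)$ for real $\varsigma$. Theorem \ref{thm.roots} now reads as follows.

\begin{lemma}\label{lem.roots}
The only roots of $M(s,\cdot)-\Km$ with $|\Im\varsigma|\le\Im\sigma(s)$ are $\sigma(s)$ and $\overline{\sigma(s)}$. They are simple if $s\ne s_1,s_2$. At a well, they form a double real root, at which the lowest eigenvalue of $M(s,\cdot)$ has a second derivative $2\mm>0$.
\end{lemma}

\subsection{Local coercivity}
We use the standard lower bound
\begin{equation}\label{eq.rough}
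\mathscr Q_h(\psi)\ge h\int_\Omega\big(\Theta_0+c\operatorname{dist}(\xx,\Gamma)-Ch^{\frac14}\big)|\psi|^2\dd\xx,
\end{equation}
see \cite{HM} or \cite[Chapters 6 and 9]{FH}. It follows from the comparison with half-spaces, whose ground energy is at least $\Theta_0+c\theta$ when the field makes an angle $\theta$ with the boundary. Near $\Gamma$ we need a finer bound.

\begin{lemma}\label{lem.coer}
Fix $R>0$, and let $v\in H^1(\Omega)$ be supported in $B(\xx,R\hbar)$.
\begin{enumerate}[\rm i)]
\item Suppose that this ball meets $\partial\Omega$ and that $\operatorname{dist}(\xx,\Gamma)\le\eps$. In $L^2(\partial\Omega\times\R_{+,\tau})$, write $v=f\uu+v^\perp$ with $v^\perp\perp\uu$. Then
\[
\qq(v)+C\|v\|^2\ge c\big(\eps^{-2}\|v^\perp\|^2+\|\mathbf pf\|^2\big).
\]
\item In all cases, $\qq(v)\ge-C\|v\|^2$. Moreover, $\qq(v)/\|v\|^2\to+\infty$, uniformly in $v$, when $\eps\to0$ and $\operatorname{dist}(\xx,\Gamma)/\hbar\to\infty$.
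\end{enumerate}
\end{lemma}

\begin{proof}
Consider first $v=f\uu+v^\perp$ on $\R_+$, and the non-negative form $\mathfrak D_\xi(v)=\|v'\|^2+\|(\xi-\tau)v\|^2-\Theta_0\|v\|^2$. We claim that, uniformly in $\xi\in\R$,
\begin{equation}\label{eq.1d}
(\xi-\xi_0)^2|f|^2+\|v^\perp\|^2+\mathfrak D_\xi(v^\perp)\le C\mathfrak D_\xi(v).
\end{equation}
For $|\xi-\xi_0|\le1$, the first two terms are controlled because $\Theta(\xi)-\Theta_0\ge c(\xi-\xi_0)^2$, the spectral gap is positive, and the ground state is Lipschitz in $\xi$. For $|\xi-\xi_0|\ge1$, the form $\mathfrak D_\xi$ controls $\|v\|^2+\|(\xi-\tau)v\|^2$, and
\[
(\xi-\xi_0)f=\langle(\xi-\tau)v,\uu\rangle+\langle v,(\tau-\xi_0)\uu\rangle.
\]
The third term is then controlled since $\mathfrak D_\xi(f\uu)=(\xi-\xi_0)^2|f|^2$.

Complete $\mathbf e/|\mathbf e|$ into an orthonormal frame near $\Gamma$. Let $P_1,P_2$ be the components of $h^{-1/2}(-ih\,\dd-\mathcal A_0)$ in this frame. We extend $P_1$ to the closed surface $\partial\Omega$ and symmetrize it. This changes it by $\OO(\eps^3)$ and makes it self-adjoint. Set
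\[
\mathfrak D(v)=\|\partial_\tau v\|^2+\|(P_1-\tau)v\|^2+\|P_2v\|^2-\Theta_0\|v\|^2.
\]
By \eqref{eq.1d} and the spectral theorem for $P_1$,
\begin{equation}\label{eq.model}
\|(P_1-\xi_0)f\|^2+\|P_2f\|^2+\|v^\perp\|^2+\mathfrak D(v^\perp)\le C\mathfrak D(v).
\end{equation}
On the support of $v$, we have $|r|\le C\eps$ and $\tau\le C/\eps$. The true metric and potential thus differ from those of $\mathfrak D$ by $\OO(r^2\tau+\eps^3(1+\tau)^2)=\OO(\eps^2(1+\tau))$. Hence
\[
|\eps^2\qq(v)-\mathfrak D(v)|\le C\eps^2\int_{\tau\le C/\eps}(1+\tau)\big(|\partial_\tau v|^2+|(P_1-\tau)v|^2+|P_2v|^2+|v|^2\big).
\]
We insert $v=f\uu+v^\perp$. By the decay of $\uu$ and \eqref{eq.model}, the right side is at most $C\eps\mathfrak D(v)+C\eps^2\|v\|^2$. The components of $\eps\mathbf p$ are $P_1-\xi_0$ and $P_2$ up to $\OO(\eps^2)$, so i) follows.

In the situation of i), assertion ii) follows from the usual magnetic inequality on a surface,
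\[
\|\mathbf pf\|^2\ge\Big|\int_{\partial\Omega}\big(b/\hbar+\OO(\eps)\big)|f|^2\Big|.
\]
If the ball does not meet $\partial\Omega$, we use $\mathscr Q_h(v)\ge h\|v\|^2$. If $\operatorname{dist}(\xx,\Gamma)\ge\eps$, we use \eqref{eq.rough}.
\end{proof}

\section{Two Grushin problems and a WKB state}\label{sec.wkb}

In Sections \ref{sec.wkb} to \ref{sec.agmon}, we work with the well $s_1$. It is the base point of the arc $I=(s_2-L,s_2)$.

\subsection{The phase}
Define $Z_0$ on $I$ by $Z_0(s_1)=0$, $Z_0'=\sigma$ for $s\ge s_1$, and $Z_0'=\overline\sigma$ for $s\le s_1$. Near $E=\nu_0$, the two roots are the values of one analytic function at $\pm\sqrt{\nu_0-E}$. The function $\operatorname{sgn}(s-s_1)\sqrt{K-\Km}$ is smooth and has a simple zero. Therefore $Z_0$ is smooth, and $\Phi=\Im Z_0\ge0$ satisfies $\Phi''(s_1)>0$.

Let $g_s$ and $g_s^*$ be smooth unit vectors spanning the kernels of $M(s,Z_0'(s))-\Km$ and of its adjoint. Set
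\[
\mathsf p(s)=\langle g_s,g_s^*\rangle,\qquad\mathsf v(s)=\langle\partial_\varsigma M(s,Z_0'(s))g_s,g_s^*\rangle.
\]
We have $\mathsf p(s_1)\ne0$. For $s\neq s_1$ the root is simple, which means that $\mathsf v(s)\ne0$. Near $s_1$, we have $\mathsf v=\mathsf pK(\nu_0\ell)^{-1}\nu'(Z_0'/\ell)$, so $\mathsf v$ has a simple zero at $s_1$.

\subsection{The formal reductions}

\begin{proposition}\label{prop.wkb}
There exist $Z_1\in C^\infty(I,\C)$ vanishing at $s_1$, numbers $\mu_k$ with $\mu_0=\Km$, and amplitudes $w_k\in C^\infty(I,\mathscr S(\R\times\overline{\R_+}))$ satisfying the Neumann condition,  such that, with $Z=Z_0+\eps Z_1$,
\[
\Big(\NN-\sum_k\eps^k\mu_k\Big)\Big(e^{iZ/\hbar}\sum_k\eps^kw_k\Big)=0
\]
as formal series. Up to relative order $\eps^3$, the solution equals $Jw^\flat$, where $w^\flat=e^{iZ/\hbar}(a_0(s)g_s(\rho)+\OO(\eps))$ and $a_0$ vanishes nowhere.
\end{proposition}

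\begin{proof}
Suppose that
\[
\begin{pmatrix}A_0&R_-\\R_+&0\end{pmatrix}^{-1}=\begin{pmatrix}E_0&E_+\\E_-&0\end{pmatrix},
\]
and let $W$ be a formal series in $\eps$ without constant term. The Neumann series gives
\begin{equation}\label{eq.grushin}
(A_0+W)\mathcal E=R_-E_-W\mathcal E,\qquad\mathcal E=\sum_{k\ge0}(-E_0W)^kE_+.
\end{equation}
Conjugation by $e^{iZ/\hbar}$ replaces $\hbar D_s$ by $Z_0'+\eps Z_1'+\eps^2D_s$.

We first apply \eqref{eq.grushin} with $A_0=N_0$, bordered by $\uu$. Then $\mathcal E=J+\OO(\eps^3)$. By \eqref{eq.lift}, the effective operator $E_-W\mathcal E$ is $\eps^2(\MM-\sum\eps^k\mu_k+\OO(\eps))$. Inside the parentheses, every other occurrence of $\mu_k$ has order at least $k+2$.

We divide by $\eps^2$ and apply \eqref{eq.grushin} again, with $A_0=M(s,Z_0')-\Km$, $R_-=g_s^*$ and $R_+=\langle\cdot,g_s\rangle$. We obtain the scalar operator
\[
\eps(\mathsf vZ_1'+b_1-\mu_1\mathsf p)+\eps^2(\mathsf vD_s+b_2-\mu_2\mathsf p)+\sum_{k\ge3}\eps^k(B_k-\mu_k\mathsf p).
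\]
The function $b_1$ does not depend on the unknowns, and the function $b_2$ depends only on $Z_1$ and $\mu_1$. The differential operator $B_k$ depends only on $Z_1,\mu_1,\dots,\mu_{k-1}$.

Choose $\mu_1=(b_1/\mathsf p)(s_1)$. Then $Z_1'=(\mu_1\mathsf p-b_1)/\mathsf v$ is smooth. Next, choose $\mu_2=(b_2/\mathsf p)(s_1)$ and
\[
a_0(s)=\exp\Big(-i\int_{s_1}^s\frac{b_2-\mu_2\mathsf p}{\mathsf v}\Big).
\]
The remaining equations for $\sum\eps^ka_k$ have the form
\[
(\mathsf vD_s+b_2-\mu_2\mathsf p)a_k=\mu_{k+2}\mathsf pa_0+\text{known terms}.
\]
We choose $\mu_{k+2}$ so that the right side vanishes at $s_1$, divide by $\mathsf v$, and solve a regular equation. Applying the two operators $\mathcal E$ concludes the proof.
\end{proof}

\subsection{One well operator, weight and quasimode}
For $0<a<S$, the set $I_a=\{s\in I:\Phi(s)\le a\}$ is a compact arc. We write $I^0=I_{2S/3}$ and $I'=I_{4S/5}$.

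Fix a smooth $V_1\ge0$ with $V_1(\gamma(s_2))>0$. We take it supported in a small ball around $\gamma(s_2)$, on which $s\notin I'$. The one well operator is $\NN_1=\NN+V_1$.

Let $G$ be smooth, with $G(a)=a$ for $a\le2S/3$, $0\le G'<1$ for $a>2S/3$, and $G$ equal to a constant $G_\infty$ for $a\ge3S/4$. Put $\Phi_\eps=\Im Z$, and
\[
\varphi(s)=G(\Phi_\eps(s))\ \text{ on }I',\qquad\varphi(s)=G_\infty\ \text{ on the rest of }\Gamma.
\]
We view $\varphi$ as a function on $\TT$. With a fixed cutoff, we interpolate between $\varphi(s)$ on $\TT$ and $G_\infty$ outside $\TT'$. Our weight and norms are
\[
\omega=e^{-\varphi/\hbar},\qquad\|v\|_\xx=\|v\|_{L^2(\Omega\cap B(\xx,\hbar))},\qquad|v|_\omega=\sup_{\xx\in\overline\Omega}\frac{\|v\|_\xx}{\omega(\xx)}.
\]
The same norm with weight $1$ is written $|v|_1$.

For $|s-s_1|\le C\eps$ we have $\Phi_\eps=\OO(\hbar)$, and $\Phi_\eps$ increases with $|s-s_1|$ further out. So $\omega$ is bounded, and it is non-increasing away from $s_1$ up to a constant factor.

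Let $\hat w$ and $\mu$ be Borel sums of the series in Proposition \ref{prop.wkb}, with $\hat w$ viewed on $\Omega$. Let $w=\chi(s)\hat w$, where $\chi=1$ near $I_{3S/4}$ and $\chi$ is supported in the interior of $I'$. The residual $\rr=(\NN_1-\mu)w$ has local norms $\OO(\eps^\infty)e^{-\Phi_\eps/\hbar}$ where $\chi=1$. Since $\Phi_\eps-\varphi\ge c>0$ on the support of $\chi'$,
\begin{equation}\label{eq.w}
|w|_\omega\le C,\qquad|\rr|_\omega=\OO(\eps^\infty),\qquad\|w\|^2=\eps^{-1}(\mathsf n_1+\OO(\eps)),\quad\mathsf n_1>0.
\end{equation}
The last formula is Laplace's method. By self-adjointness the $\mu_k$ are real, and we take $\mu$ real.

\subsection{Two functionals}
Fix a smooth non-decreasing $\eta$ with $\eta=0$ on $(-\infty,-1]$ and $\eta=1$ on $[1,\infty)$. Set $\eta_s=\eta((\cdot-s)/\hbar)$ and $\zeta_s=\eta'((\cdot-s)/\hbar)$. For $s\in I'$, define
\[
\varpi(s)^2=\langle\hat w,\zeta_s\hat w\rangle\asymp e^{-2\Phi_\eps(s)/\hbar},\qquad c_v(s)=\frac{\langle v,\zeta_s\hat w\rangle}{\varpi(s)^2},\qquad v^\sharp=v-c_vw.
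\]
Thus $c_v$ is the local coefficient of $v$ along the WKB state, and $c_w=1$ near $I^0$.

The second functional is a flux. For $s\in I^0$, let $T_s=\eta_sw+[J,\eta_s]w^\flat$ and
\begin{equation}\label{eq.flux}
\FF_s(v)=\langle(\NN_1-\mu)v,T_s\rangle-\langle v,\eta_s\rr\rangle=\langle v,(\NN_1-\mu)T_s-\eta_s\rr\rangle.
\end{equation}
The last test function is supported over $[s-\hbar,s+\hbar]$. There, $T_s=J(\eta_sw^\flat)+\OO(\eps^3\varpi(s))$. By \eqref{eq.lift},
\begin{equation}\label{eq.test}
(\NN_1-\mu)T_s-\eta_s\rr=([\MM,\eta_s]w^\flat)\uu+\OO(\eps\varpi(s)),
\end{equation}
with rapid decay in $(\rho,\tau)$. We also have
\begin{equation}\label{eq.fluxbound}
|\FF_s(v)|\le\omega(s)^2\big(C\hbar^{-1}|(\NN_1-\mu)v|_\omega+\OO(\eps^\infty)|v|_\omega\big).
\end{equation}
For $s\ge s_1$, this follows from the first expression in \eqref{eq.flux} and the monotonicity of $\omega$. For $s\le s_1$, replace $T_s$ and $\eta_s$ by $T_s-w$ and $\eta_s-1$, which does not change $\FF_s$.

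\section{Limit solutions}\label{sec.limit}

We consider sequences $\eps=\eps_n\to0$ and extract subsequences freely. Points $\mathsf s_n$ of $\Gamma$ come with the variable $x=(s-\mathsf s_n)/\hbar$.

\subsection{Compactness}

\begin{lemma}\label{lem.comp}
Let $V$ be a fixed smooth function, let $E_n\to E$, and let $v_n\in\operatorname{Dom}\NN$. Put $f_n=(\NN+V-E_n)v_n$.
\begin{enumerate}[\rm i)]
\item Suppose that $\operatorname{dist}(\xx_n,\Gamma)/\hbar\to\infty$, and that $v_n$ and $f_n$ are bounded in $L^2(\Omega\cap B(\xx_n,2\hbar))$. Then $\|v_n\|_{\xx_n}\to0$.
\item Let $\mathsf s_n\to s_*$. Suppose that, for each $R$, $\|v_n\|_\xx$ is bounded and $\|f_n\|_\xx\to0$, uniformly for $\xx\in\TT$ with $|x|\le R$. Then, along a subsequence, $\tilde v_n-U(x,\rho)\uu(\tau)$ tends to $0$ in $L^2$ on each ball $B(\gamma(\mathsf s_n),R\hbar)$, where
\[
(\MM_{s_*}+V(\gamma(s_*))-E)U=0.
\]
\end{enumerate}
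\end{lemma}

\begin{proof}
For a cutoff $\chi$ at scale $\hbar$, \eqref{eq.ims} bounds $\qq(\chi v_n)$ from above. Assertion i) follows from Lemma \ref{lem.coer} ii).

In case ii), Lemma \ref{lem.coer} i) shows that $(\chi v_n)^\perp\to0$. It also shows that the coefficient of $\uu$ is bounded in $H^1(\R^2_{x,\rho})$. Rellich's theorem gives the convergence. The equation follows by testing against $Jf$, with $f\in C_0^\infty(\R^2_{x,\rho})$, and using \eqref{eq.lift}.
\end{proof}

Our two functionals pass to the limit in case ii), because their test functions decay rapidly in $(\rho,\tau)$. For $s_*\in I'$, choose $\varpi_n\in\C$ with $|\varpi_n|=\varpi(\mathsf s_n)$ such that $\hat w/\varpi_n$ tends to $W\uu$. Here $W$ is a positive multiple of $e^{iZ_0'(s_*)x}g_{s_*}$. Then
\begin{equation}\label{eq.limits}
\varpi_nc_{v_n}(\mathsf s_n+\hbar x)\to\frac{\langle U,\eta'(\cdot-x)W\rangle}{\langle W,\eta'(\cdot-x)W\rangle},\qquad
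\frac{\FF_{\mathsf s_n}(v_n)}{\overline{\varpi_n}}\to\langle U,[\MM_{s_*},\eta]W\rangle.
\end{equation}
The first limit holds in $C^1_{\rm loc}(\R_x)$, and the second holds when $\mathsf s_n\in I^0$.

\subsection{A Liouville property}
Let $g(\varsigma)$ be an analytic continuation of the ground state of $M(s_1,\varsigma)$, equal to $g_{s_1}$ at $\varsigma_1=\sigma(s_1)$. At the well, we have $W=e^{i\varsigma_1x}g_{s_1}$. The double root gives a second solution,
\[
W'=e^{i\varsigma_1x}\big(xg_{s_1}-i\partial_\varsigma g(\varsigma_1)\big).
\]

\begin{lemma}\label{lem.liou}
Let $(\MM_s-E)U=0$. Suppose that, for some $a\in\R$, the $L^2$ norm of $U$ on the unit square centered at $(x,\rho)$ is $\OO((1+|x|)e^{-ax})$.
\begin{enumerate}[\rm i)]
\item If $M(s,\cdot)-E$ has no root on the line $\Im\varsigma=a$, then $U=0$.
\item Let $E=\Km$, $s\in I'$ and $a=\Phi'(s)$. Then $U\in\C W$ if $s\ne s_1$, and $U\in\C W+\C W'$ if $s=s_1$.
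\end{enumerate}
\end{lemma}

\begin{proof}
The partial Fourier transform of the tempered distribution $e^{ax}U$ is annihilated by $M(s,\cdot+ia)-E$. It therefore vanishes at all real frequencies where this operator is invertible. This proves i).

In case ii), Lemma \ref{lem.roots} shows that it is supported at a single frequency. So $U$ is $e^{iZ_0'(s)x}$ times a polynomial in $x$ with coefficients in $\mathscr S'(\R)$. These coefficients form a Jordan chain, and they are Schwartz by ellipticity. The multiplicities in Lemma \ref{lem.roots} give the conclusion.
\end{proof}

\subsection{The limiting flux}
Let $g^*\in\ker(M(s,\overline\varsigma)-\Km)$ and $f\in\mathscr S(\R)$. We have
\[
\big\langle e^{i\varsigma'x}f,[\MM_s,\eta]e^{i\overline\varsigma x}g^*\big\rangle
=i\,\frac{\langle(M(s,\varsigma')-\Km)f,g^*\rangle}{\varsigma'-\varsigma}\int_\R e^{i(\varsigma'-\varsigma)x}\eta'\,\dd x.
\]
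For $\Im\varsigma'>\Im\varsigma$, this follows by moving $\MM_s-\Km$ to the left. It extends to all $\varsigma'$ by analyticity. For $g\in\ker(M(s,\varsigma)-\Km)$, the limit $\varsigma'\to\varsigma$ gives
\begin{equation}\label{eq.wronsk}
\big\langle e^{i\varsigma x}g,[\MM_s,\eta]e^{i\overline\varsigma x}g^*\big\rangle=i\langle\partial_\varsigma M(s,\varsigma)g,g^*\rangle.
\end{equation}
At the well, the choice $f=g(\varsigma')$ gives $i\mm(\varsigma'-\varsigma_1)+\OO((\varsigma'-\varsigma_1)^2)$. Consequently, for $U=\alpha W+\alpha'W'$,
\begin{equation}\label{eq.jordan}
\langle U,[\MM_{s_1},\eta]W\rangle=\mm\alpha',\qquad\partial_x\langle U,\eta'(\cdot-x)W\rangle=\alpha'.
\end{equation}

\section{Optimal Agmon estimates along the contour}\label{sec.agmon}

\subsection{The weighted estimate}
We measure the distance from $v$ to local multiples of $w$ by
\[
e_\omega(v)=|v^\sharp|_\omega+\sup_{s\in I'}\hbar|c_v'(s)|\frac{\varpi(s)}{\omega(s)}.
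\]

\begin{theorem}\label{thm.agmon}
For $\eps$ small enough and all $v\in\operatorname{Dom}\NN$,
\[
|v|_\omega\le C\hbar^{-3}\big(|(\NN_1-\mu)v|_\omega+|c_v(s_1)|\big).
\]
\end{theorem}

\begin{proof}
Let $\theta=\Phi_\eps-\varphi$ on $I'$. This function vanishes near $s_1$ and is non-decreasing away from $s_1$, and $\varpi/\omega\asymp e^{-\theta/\hbar}$. Integrating $c_v'$, we get
\begin{equation}\label{eq.c}
|c_v(s)|e^{-\theta(s)/\hbar}\le|c_v(s_1)|+\frac{Ce_\omega(v)}\hbar\Big|\int_{s_1}^se^{(\theta(s')-\theta(s))/\hbar}\dd s'\Big|.
\end{equation}
Hence $|v|_\omega\le C(|c_v(s_1)|+\hbar^{-1}e_\omega(v))$. It is thus enough to exclude a sequence with
\[
e_\omega(v)=1,\qquad|(\NN_1-\mu)v|_\omega+|c_v(s_1)|\le\hbar^2.
\]
For such a sequence, $|v|_\omega\le C/\hbar$. Choose points $\xx_n\to\xx_*$ at which one of the two quotients defining $e_\omega(v)$ is at least $\frac13$; for the second quotient, $\xx_n\in\Gamma$. When they are defined, let $\mathsf s_n=s(\xx_n)$ and $s_*=s(\xx_*)$.

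\emph{Normalization.} Call $\xx_*$ critical if it lies in the support of $\chi_0$ and $s_*\in I^0$. In that case we put
\[
v_n=\frac{v-c_v(\mathsf s_n)w}{\omega(\xx_n)}=\frac{v^\sharp+(c_v-c_v(\mathsf s_n))w}{\omega(\xx_n)}.
\]
Here $\theta'(\mathsf s_n)\to0$. So the local norms of $v_n$ are bounded, in the limit, by $C(1+|x|)e^{-\Phi'(s_*)x}$.

Otherwise we put $v_n=v/\omega(\xx_n)$. If $s_*\in I'\setminus I^0$, then $|\theta'|\ge c>0$ near $s_*$, and \eqref{eq.c} gives $|c_v|\varpi\le C\omega$ there. In the other non-critical cases, $w=0$ near $\xx_*$. Thus $\|v\|_\xx\le C\omega(\xx)$ near $\xx_*$. If $\xx_*\in\Gamma$, this holds on the whole part of $\TT$ over a neighborhood of $s_*$.

In both cases, $(\NN_1-\mu)v_n\to0$ locally. Suppose that $\operatorname{dist}(\xx_n,\Gamma)/\hbar\to\infty$. Lemma \ref{lem.comp} i) and the transverse decay of $w$ then give $\|v^\sharp\|_{\xx_n}/\omega(\xx_n)\to0$, contrary to the choice of $\xx_n$. Hence $\xx_n$ stays within $\OO(\hbar)$ of $\Gamma$, and Lemma \ref{lem.comp} ii) provides a limit $U$. By \eqref{eq.limits} and the choice of $\xx_n$, we have $U\ne0$.

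\emph{The non-critical case.} The local norms of $U$ are $\OO(e^{-ax})$, with $a=\lim\varphi'(\mathsf s_n)$. If $s_*\in I'$, then $V_1(\gamma(s_*))=0$ and $|a|<\Im\sigma(s_*)$. If $s_*\notin I'$, then $a=0$ and $K+V_1>\Km$ at $s_*$. In either case the line $\Im\varsigma=a$ carries no root, so $U=0$.

\emph{The critical case.} Lemma \ref{lem.liou} gives $U=\alpha W$, or $U=\alpha W+\alpha'W'$ when $s_*=s_1$. In the latter case, \eqref{eq.fluxbound} shows that $\FF_{\mathsf s_n}(v_n)=\OO(\hbar\varpi(\mathsf s_n))$. So $\alpha'=0$, by \eqref{eq.limits} and \eqref{eq.jordan}. Finally, $c_{v_n}(\mathsf s_n)=0$ forces $\alpha=0$.

Both cases contradict $U\neq0$.
\end{proof}

\begin{corollary}\label{cor.wkb}
The operator $\NN_1$ has exactly one eigenvalue $\mu_*$ in $[\mu-\hbar^6,\mu+\hbar^6]$, counted with multiplicity, and $\mu_*=\mu+\OO(\eps^\infty)$. There is an associated normalized eigenfunction $u_1$ such that
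\[
\big|u_1-w/\|w\|\big|_\omega=\OO(\eps^\infty).
\]
\end{corollary}

\begin{proof}
By \eqref{eq.w}, some eigenvalue equals $\mu+\OO(\eps^\infty)$. Let $\NN_1v=\mu'v$ with $|\mu'-\mu|\le\hbar^6$. We apply Theorem \ref{thm.agmon} to $v'=v-c_v(s_1)w$ and absorb the term $(\mu'-\mu)v'$. This gives
\[
|v'|_\omega\le|c_v(s_1)|\big(C\hbar^{-3}|\mu'-\mu|+\OO(\eps^\infty)\big).
\]
Since $\|v'\|\le C\hbar^{-3/2}|v'|_\omega$, the angle between $v$ and $\C w$ tends to $0$. Two such eigenfunctions cannot be orthogonal.
\end{proof}

\subsection{A rough estimate for all low-lying states}
It remains to prove that $\mu_*$ is the lowest eigenvalue. Let $\Sigma_j=\TT\cap\{s=s_j\}$.

\begin{lemma}\label{lem.rough}
Let $(H,\Sigma)$ be $(\NN_1,\Sigma_1)$ or $(\NN,\Sigma_1\cup\Sigma_2)$. Let $Hv=Ev$, with $|v|_1=1$ and $E\le\Km+o(1)$. Then $E\to\Km$. Outside any fixed neighborhood of $\Sigma$, we have $\|v\|_\xx=\OO(e^{-c/\hbar})$ for some $c>0$.
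\end{lemma}

\begin{proof}
Choose $\xx_n$ with $\|v\|_{\xx_n}\ge\frac12$. By \eqref{eq.ims} and Lemma \ref{lem.coer}, $E$ is bounded below. Lemma \ref{lem.comp} gives a non-zero limit with bounded local norms. By Lemma \ref{lem.liou}, the limit pencil has a real root. This forces $E\to\Km$.

Now take a smooth $\tilde\varphi\ge0$ which vanishes near $\Sigma$, is a positive constant outside a small neighborhood of $\Sigma$, and depends only on $s$ in $\TT$. After multiplication by a small constant, $|\tilde\varphi'|<\Im\sigma$ wherever $\tilde\varphi'\ne0$ on $\Gamma$. We repeat the argument at a maximum point of $e^{\tilde\varphi(\xx)/\hbar}\|v\|_\xx$. By Lemmas \ref{lem.roots} and \ref{lem.liou}, this point tends to a well, near which $\tilde\varphi=0$. So the maximum is $1$.
\end{proof}

\subsection{The WKB state is the ground state}

\begin{proposition}\label{prop.ground}
For small $\eps$, $\mu_*$ is the lowest eigenvalue of $\NN_1$.
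\end{proposition}

\begin{proof}
Otherwise, there is a sequence with $\NN_1v=(\mu-\delta)v$, $\delta\ge\hbar^6$ and $|v|_1=1$. By Lemma \ref{lem.rough}, $\delta\to0$. Let $\Lambda=e_1(v)+\sqrt\delta$, where $e_1$ is $e_\omega$ with weight $1$. On $I^0$, set
\[
\psi=c_v\varpi,\qquad\Psi=-\frac{\delta\langle v,\eta_sw\rangle+\langle v,\eta_s\rr\rangle}{\mm\varpi},\qquad k=-\frac{\hbar\varpi'}\varpi=\Phi_\eps'+\OO(\hbar).
\]
By \eqref{eq.flux}, $\Psi=\FF_s(v)/(\mm\varpi)+\OO(\eps\delta)$. The function $\psi$ is bounded. Also $\sup|\psi|\ge c>0$, because the limit of $v$ at a maximum of $\|v\|_\xx$ is a non-zero multiple of $W$.

\emph{A differential system.} We claim that, uniformly on $I^0$,
\begin{equation}\label{eq.claim}
\hbar c_v'\varpi=\Psi+o(\Lambda),\qquad e_1(v)\le C\sup|\Psi|+o(\Lambda).
\end{equation}
Away from $\Sigma_1$, all the local quantities involved are $o(\Lambda)$, by Lemma \ref{lem.rough}. For $\mathsf s_n\to s_1$, consider $v_n=(v-c_v(\mathsf s_n)w)/\Lambda$. Its local norms are $\OO(1+|x|)$ in the limit, and $(\NN_1-\mu)v_n\to0$ locally since $\delta/\Lambda\le\sqrt\delta$. Lemma \ref{lem.comp} i) deals with the points at distance $\gg\hbar$ from $\Gamma$.

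Near $\Gamma$, the limit of $v_n$ is $\alpha W+\alpha'W'$. We have $|\alpha|\le C|\alpha'|$ because $c_{v_n}(\mathsf s_n)=0$. Moreover, $\FF_{\mathsf s_n}(w)=\OO(\eps^\infty\varpi^2)$ by \eqref{eq.fluxbound}. So \eqref{eq.claim} follows from \eqref{eq.limits} and \eqref{eq.jordan}.

In particular, $\Psi=\OO(\Lambda)$. Since $\hbar\partial_s\eta_s=-\zeta_s$, we obtain
\begin{equation}\label{eq.ode}
\hbar\psi'=-k\psi+\Psi+o(\Lambda),\qquad\hbar\Psi'=k\Psi+\frac\delta\mm\psi+\OO(\eps^\infty).
\end{equation}
At a maximum point of $|\psi|$, the first equation gives $k=\OO(\Lambda)$. This point is therefore within $\OO(\Lambda+\eps)$ of $s_1$.

\emph{First case: $\Lambda=o(\eps)$.} On each interval $|s-s_1|\le R\eps$, the function $c_v$ converges uniformly to a constant, which is not zero. Since $\psi$ is bounded and $\varpi$ has Gaussian decay at scale $\eps$,
\[
|\langle v,w\rangle|=\Big|\hbar^{-1}\int_{I^0}\psi\varpi\,\dd s\Big|+\OO(\eps^\infty)\asymp\eps^{-1}.
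\]
But $\delta\langle v,w\rangle=-\langle v,\rr\rangle=\OO(\eps^\infty)$, which contradicts $\delta\ge\hbar^6$.

\emph{Second case: $\Lambda\ge c\eps$.} Let $\delta_*=\lim\delta/(\mm\Lambda^2)$. If $\delta_*>0$, let $\mathsf s_n$ maximize $|\psi|$. If $\delta_*=0$, then $\sup|\Psi|\ge c\Lambda$ by \eqref{eq.claim}, and we let $\mathsf s_n$ maximize $|\Psi|$. In that case \eqref{eq.ode} gives $k(\mathsf s_n)=o(\Lambda)$. In both cases $\mathsf s_n\to s_1$.

Use the variable $y=\Lambda(s-\mathsf s_n)/\hbar$. Since $\hbar/\Lambda^2$ is bounded and $\Phi''(s_1)>0$, the function $k/\Lambda$ converges locally to a non-decreasing affine function $k_*$. By Ascoli's theorem, $(\psi,\Psi/\Lambda)$ converges to a bounded solution on $\R$ of
\[
\psi_*'=-k_*\psi_*+\Psi_*,\qquad\Psi_*'=k_*\Psi_*+\delta_*\psi_*.
\]
The bounded function $P=\Re(\psi_*\overline{\Psi_*})$ satisfies $P'=|\Psi_*|^2+\delta_*|\psi_*|^2$.

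If $\delta_*>0$, then $P'\ge2\sqrt{\delta_*}|P|$. This forces $P=0$ and $\psi_*=0$, whereas $\psi_*(0)\ne0$. If $\delta_*=0$, then $k_*(0)=0$, so $|\Psi_*|\ge|\Psi_*(0)|>0$ everywhere and $P$ is unbounded. Both are contradictions.
\end{proof}

\section{Interaction matrix and eigenvalue splitting}\label{sec.int}

\subsection{Reduction to two states}
Let $V_2$ be the image of $V_1$ under the symmetry, and $\NN_2=\NN+V_2$. The symmetry preserves the two-form $\dd x_1\wedge\dd x_2$ up to sign. So $\NN_1$ and $\NN_2$ are unitarily or antiunitarily equivalent.

Sections \ref{sec.wkb} to \ref{sec.agmon} apply to $\NN_2$ and $s_2$. We use superscripts $(1)$ and $(2)$ for the objects attached to each well. The ground states $u_1,u_2$ have the same energy $\mu_*$, with a gap at least $\hbar^6/2$ above it. Also $\langle u_1,u_2\rangle=\OO(\eps^\infty)$.

The operator $\NN$ has at most two eigenvalues in $(-\infty,\mu_*+\hbar^7]$. To see this, fix $\chi_1^2+\chi_2^2=1$, with $\chi_j=1$ near $\Sigma_j$ and $\chi_jV_j=0$. Three such eigenfunctions would span a unit vector $v$ with $\chi_jv\perp u_j$ for $j=1,2$. Then \eqref{eq.ims} and Lemma \ref{lem.rough} would give $\qq(v)\ge\mu_*+\hbar^6/2-\OO(\eps^\infty)$, which is impossible.

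Let $\Pi$ be the corresponding spectral projection. Since $G_\infty\ge2S/3$, Corollary \ref{cor.wkb} shows that $u_j=\OO(e^{-3S/(5\hbar)})$ in $L^2(\operatorname{supp}V_j)$. As $(\NN-\mu_*)u_j=-V_ju_j$, the vectors $\Pi u_1,\Pi u_2$ form a basis of $\operatorname{Ran}\Pi$, with Gram matrix $1+\OO(\eps^\infty)$. Moreover,
\[
\langle(\NN-\mu_*)\Pi u_j,\Pi u_k\rangle=-\langle V_ju_j,u_k\rangle+\OO(\hbar^{-7}e^{-6S/(5\hbar)}).
\]
The diagonal terms are absorbed in the remainder. With $\mathcal I=-\langle V_1u_1,u_2\rangle$, we get
\begin{equation}\label{eq.split}
\lambda_2(h)-\lambda_1(h)=2h^{\frac43}|\mathcal I|\,(1+\OO(\eps^\infty))+\OO(e^{-11S/(10\hbar)}).
\end{equation}

\subsection{Computation of the interaction}

\subsubsection{Two fluxes}
Let $s_+\in(s_1,s_2)$ and $s_-\in(s_2,s_1+L)$ divide the actions $S_+$ and $S_-$ into equal halves. On $\TT'$, let $\tilde\eta$ be the function of $s$ equal to $\eta_{s_+}$ near $s_+$, equal to $1-\eta_{s_-}$ near $s_-$, and locally constant elsewhere. We extend it to $\Omega$ with a fixed cutoff. It equals $1$ on $\operatorname{supp}V_1$ and $0$ on $\operatorname{supp}V_2$. Therefore
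\[
\mathcal I=\qq(u_1,\tilde\eta u_2)-\qq(\tilde\eta u_1,u_2).
\]
This is the integral of $\nabla\tilde\eta$ against the magnetic current of the pair $(u_1,u_2)$. By \eqref{eq.ims}, the local estimates of Corollary \ref{cor.wkb} also hold for magnetic gradients, with a polynomial loss.

Outside $\TT'$, we have $\varphi^{(1)}+\varphi^{(2)}\ge4S/3$. Hence
\[
\mathcal I=\mathcal I_++\mathcal I_-+\OO(e^{-(S+c)/\hbar}),
\]
where $\mathcal I_\pm$ is the contribution of $\TT'\cap\{|s-s_\pm|\le\hbar\}$. If $S_\pm>S$, then $2G(S_\pm/2)>S$, and $\mathcal I_\pm$ is also $\OO(e^{-(S+c)/\hbar})$. The corresponding term in Theorem \ref{thm.main} is then part of the remainder, whatever its constants are.

\subsubsection{End of the proof of Theorem \ref{thm.main}}
Suppose that $S_+=S$. Near $s_+$, both weights are the optimal ones. By Corollary \ref{cor.wkb}, we may replace $u_j$ by $w^{(j)}/\|w^{(j)}\|$, with an error $\OO(\eps^\infty)\varpi^{(1)}\varpi^{(2)}(s_+)$. Up to the same error,
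\[
\mathcal I_+=\frac{\langle w^{(1)},[\NN,\eta_{s_+}]w^{(2)}\rangle}{\|w^{(1)}\|\,\|w^{(2)}\|}=\frac{\FF^{(2)}_{s_+}(w^{(1)})}{\|w^{(1)}\|\,\|w^{(2)}\|}.
\]
Indeed, the corrector $T_{s_+}^{(2)}-\eta_{s_+}w^{(2)}$ is paired only with the residual of $w^{(1)}$.

At $s_+$, the two WKB states have momenta $\sigma(s_+)$ and $\overline{\sigma(s_+)}$. By \eqref{eq.w}, \eqref{eq.test} and \eqref{eq.wronsk},
\begin{equation}\label{eq.final}
\begin{gathered}
\mathcal I_+=\eps\,(\mathsf c_++\OO(\eps))\,e^{i(\Xi^{(1)}-\Xi^{(2)})}\exp\Big(\frac i\hbar\big(Z^{(1)}-\overline{Z^{(2)}}\big)(s_+)\Big),\\
\mathsf c_+=\frac{i}{\sqrt{\mathsf n_1\mathsf n_2}}\;a_0^{(1)}\,\overline{a_0^{(2)}}\,\big\langle\partial_\varsigma M\,g^{(1)},g^{(2)}\big\rangle\Big|_{s=s_+}.
\end{gathered}
\end{equation}
The constant $\mathsf c_+$ is not zero, because the root is simple and the amplitudes vanish nowhere. The phases are
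\[
\Xi^{(1)}-\Xi^{(2)}=\int_{s_1}^{s_2}\Big(\frac{\mathbf A\cdot\gamma'}h+\frac{\xi_0\cos\vartheta}{h^{1/2}}\Big)\dd s,\qquad
\big(Z_0^{(1)}-\overline{Z_0^{(2)}}\big)(s_+)=\int_{s_1}^{s_2}\sigma\,\dd s.
\]

If $S_-=S$, the same computation applies at $s_-$, with a constant $\mathsf c_-\neq0$. The two integrals now run from $s_1+L$ down to $s_2$, and $\sigma$ is replaced by $\overline\sigma$. The real parts of the phases thus combine, in $\mathcal I_+/\mathcal I_-$, into integrals over the whole contour.

Let $z_\pm=(Z_1^{(1)}-\overline{Z_1^{(2)}})(s_\pm)$. Theorem \ref{thm.main} follows from \eqref{eq.split} and $h^{4/3}\eps=h^{3/2}$, with
\[
C_\pm=2|\mathsf c_\pm|,\qquad S_\pm'=\Im z_\pm,\qquad F_1=\Re(z_+-z_-),\qquad F_0=\arg(\mathsf c_+/\mathsf c_-).\qed
\]

\subsubsection{Proof of Corollary \ref{cor.cross}}
The isometry has no fixed point on $\Gamma$, so it acts there by $s\mapsto s+L/2$. Composition with it is a unitary involution $\mathcal U$ commuting with $\mathscr L_h$. We choose $u_2=\mathcal Uu_1$. A change of variables then gives $\mathcal I_-=\overline{\mathcal I_+}$. Comparing moduli in \eqref{eq.final}, we find $C_+=C_-$ and $\mathcal S_+=\mathcal S_-$, whence the formula.

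The vectors $\Pi(u_1\pm u_2)$ are the lowest even and odd eigenfunctions, and their energies are the two lowest eigenvalues of $\NN$. The difference of these energies is continuous in $h$ and equals $4\Re\mathcal I_++o(|\mathcal I_+|)$.

The number $\mathcal I_+$ does not depend on the phase of $u_1$, and it is continuous in $h$ because $\mu_*$ is simple. Since $\mathcal I_+/\overline{\mathcal I_+}=e^{iF(h)+o(1)}$ and $\Re\sigma>0$ by Lemma \ref{lem.p}, the function $F$ and the argument of $\mathcal I_+$ are unbounded as $h\to0$. The difference of the two energies therefore changes sign infinitely often.\qed

\begin{thebibliography}{99}
\bibitem{AA} K. Abou Alfa, Tunneling effect in two dimensions with vanishing magnetic fields, arXiv:2212.04289.
\bibitem{AL} M. Avellaneda and F.-H. Lin, Compactness methods in the theory of homogenization, \emph{Comm. Pure Appl. Math.} 40 (1987).
\bibitem{BHR16} V. Bonnaillie-No\"el, F. H\'erau and N. Raymond, Magnetic WKB constructions, \emph{Arch. Ration. Mech. Anal.} 221 (2016).
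\bibitem{BHR} V. Bonnaillie-No\"el, F. H\'erau and N. Raymond, Purely magnetic tunneling effect in two dimensions, \emph{Invent. Math.} 227 (2022); arXiv:1912.04035.
\bibitem{FGMR} S. Fournais, Y. Guedes Bonthonneau, L. Morin and N. Raymond, Tunneling between magnetic wells in two dimensions, arXiv:2502.17290.
\bibitem{FH} S. Fournais and B. Helffer, \emph{Spectral Methods in Surface Superconductivity}, Birkh\"auser, 2010.
\bibitem{FHK} S. Fournais, B. Helffer and A. Kachmar, Tunneling effect induced by a curved magnetic edge, arXiv:2201.13423.
\bibitem{GS} I. C. Gohberg and E. I. Sigal, An operator generalization of the logarithmic residue theorem and the theorem of Rouch\'e, \emph{Math. USSR Sb.} 13 (1971).
\bibitem{He} B. Helffer, The Montgomery model revisited, \emph{Colloq. Math.} 118 (2010).
\bibitem{HKS} B. Helffer, A. Kachmar and M. P. Sundqvist, Flux and symmetry effects on quantum tunneling, arXiv:2307.06712.
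\bibitem{HM} B. Helffer and A. Morame, Magnetic bottles for the Neumann problem: curvature effects in the case of dimension 3 (general case), \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 37 (2004).
\bibitem{HS} B. Helffer and J. Sj\"ostrand, Multiple wells in the semi-classical limit I, \emph{Comm. Partial Differential Equations} 9 (1984).
\bibitem{HR} F. H\'erau and N. Raymond, Semiclassical spectral gaps of the 3D Neumann Laplacian with constant magnetic field, \emph{Ann. Inst. Fourier} 74 (2024).
\bibitem{LP} K. Lu and X.-B. Pan, Surface nucleation of superconductivity in 3-dimensions, \emph{J. Differential Equations} 168 (2000).
\bibitem{PR} Pham The Lai and D. Robert, Sur un probl\`eme aux valeurs propres non lin\'eaire, \emph{Israel J. Math.} 36 (1980).
\end{thebibliography}

\end{document}
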